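\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\AhA}{A\times\widehat{A}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Gabor bases with finite time-frequency support]{Gabor orthonormal bases with finite time-frequency support on locally compact Abelian groups}
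\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a locally compact Abelian group, the set $S$ where a non-zero short-time Fourier transform $V_gf$ does not vanish has measure at least $1$. Nicola found all the pairs $f,g$ with $|S|=1$, and with them all the maximally localized Gabor orthonormal bases. We extend his theorem to every finite value of $|S|$, with polynomial bounds which do not depend on the group: $f$ and $g$ are linear combinations of at most $|S|^C$ elements of one maximally localized Gabor orthonormal basis, where $C$ is an absolute constant. The polynomial growth is necessary. We also show that the only value of $|S|$ strictly between $1$ and $2$ is $3/2$, and we find all the functions and all the Gabor orthonormal bases for which it occurs. The main tool is a polynomial Freiman--Ruzsa theorem for sets with small sums of dilates, valid in every finite Abelian group. It also gives Marton's conjecture in groups of exponent $N$ with an exponent of the optimal order $\log N$.
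\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $A$ is a locally compact Abelian (LCA) group and $\hA$ is its dual. A point $z=(x,\xi)$ of the phase space $\AhA$ acts on $L^2(A)$ by the time-frequency shift
\[
\pi(z)f(y)=\langle y,\xi\rangle f(y-x).
\]
An orthonormal basis of the form $\cG(f,\Gamma)=\{\pi(z)f:\ z\in\Gamma\}$, with $\Gamma\subset\AhA$, is called a Gabor orthonormal basis. For $f,g\in L^2(A)$ we consider the short-time Fourier transform and its support,
\[
V_gf(z)=\langle f,\pi(z)g\rangle_{L^2(A)},\qquad S(f,g)=\{z\in\AhA:\ V_gf(z)\neq0\},
\]
and we write $G_f=S(f,f)$ for the support of the ambiguity function $V_ff$. Supports are always understood without taking the closure.

If $f$ and $g$ are non-zero, the uncertainty principle gives
\begin{equation}\label{eq up}
|S(f,g)|\geq1,
\end{equation}
see \cite{grochenig98,kpr}. A unit vector $h\in L^2(A)$ is {\it maximally localized} if $|G_h|=1$. Nicola \cite{nicola}, after treating finite cyclic groups in \cite{nicola-cyclic}, proved that these functions are the normalized multiples of translates of subcharacters of second degree, and that equality holds in \eqref{eq up} exactly when $f$ and $g$ are multiples of time-frequency shifts of one such $h$. In that case $G_h$ is a maximal compact open isotropic subgroup of $\AhA$, and the shifts of $h$ along a set of coset representatives of $G_h$ form an orthonormal basis. These are the maximally localized Gabor orthonormal bases. Their elements are the stabilizer states of quantum information theory \cite{nicola-stab}; see also \cite{abhinav} for local fields.

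It is natural to ask what remains of this picture when $|S(f,g)|>1$. On $\mathbb{R}^d$, and on certain other LCA groups, the support always has infinite measure \cite{jaming,janssen,green-mitkovski}. On $\Z_2^n$ the number $2^n|G_f|$ is the Pauli rank of $f$, whose minimizers were identified in \cite{bu-koh}. For that group it is also known that an ambiguity function with large $L^4$-norm forces a large correlation with one stabilizer state \cite{abd,bdh,mt}. A stability result for the Donoho--Stark inequality, close to the case of equality, was recently given in \cite{massoulie}. We are not aware of an exact structure theorem, valid on all LCA groups, for any value of $|S(f,g)|$ in $(1,\infty)$.

Our main result (Theorem \ref{thm main}) covers all these values at once.

{\it Let $A$ be any LCA group, let $f,g\in L^2(A)\setminus\{0\}$ and suppose that $K=|S(f,g)|<\infty$. There is a maximally localized $h$ such that $S(f,g)$ meets at most $K^C$ cosets of $G_h$, and each of $f,g$ is a linear combination of at most $K^C$ elements of the Gabor orthonormal basis generated by $h$. Here $C$ is an absolute constant; one can take $C=6004$.}

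For $K=1$ this is the case of equality in \eqref{eq up}. Conversely, two combinations of $n$ elements of such a basis have $|S(f,g)|\leq n^2$. Hence the measure of the support and the least number of terms are polynomially equivalent, uniformly in the group. The exponent $C$ cannot be smaller than $\log2/\log(3/2)=1.709\ldots$ (Example \ref{ex sharp}). We do not determine its best value. For small supports, however, we obtain a complete answer (Theorem \ref{thm small}).

{\it If $f,g\neq0$ and $|S(f,g)|<2$, then $|S(f,g)|$ equals $1$ or $3/2$. The value $3/2$ is attained exactly by an explicit family of combinations of two maximally localized functions.}

In particular, the conclusion of Nicola's theorem already follows from the hypothesis $|S(f,g)|<3/2$, and the constant $3/2$ is optimal.

Let us outline the proof of the main result. The product $V_gf\,\overline{V_fg}$ is its own symplectic Fourier transform, a fact already exploited on $\mathbb{R}^d$ in \cite{jaming,gz}. Combined with the Donoho--Stark inequality, it shows that $S=S(f,g)$ satisfies $|S+S|\leq|S|^2$. This is not enough: a square of side $\lfloor\sqrt p\rfloor$ in $\Z_p\times\Z_p$ has a small sumset, but is far from every subgroup. We therefore pass to a finite subquotient of $\AhA$ and apply Galois conjugation, which preserves zero sets and dilates frequencies. This produces a large set $B\subset S$ such that $B-\lambda\cdot B$ is small for {\it every} invertible dilation $\lambda$. Finally we prove that such a set is close to a subgroup, with bounds that are polynomial and independent of the ambient group (Theorem \ref{thm pfr}).

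The last step uses the entropy method of Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2}; see also \cite{raghavan,prs} for later work in this area. From \cite{ggmt1} we take the fibring inequality, the decrement scheme and the use of a Balog--Szemer\'edi--Gowers inequality. The concluding argument of \cite{ggmt1,ggmt2} depends on the exponent $N$ of the group, and we replace it by an averaging over random invertible matrices. As a byproduct, the bound $(2K)^{O(N^3)}$ in Marton's conjecture, proved in \cite{ggmt2}, is improved to $(2K)^{O(\log N)}$ (Corollary \ref{cor marton}).

For Gabor orthonormal bases we obtain the following (Theorems \ref{thm band} and \ref{thm basis}).

{\it Every Gabor orthonormal basis $\cG(f,\Gamma)$ with $|G_f|<\infty$ is obtained from a maximally localized one by a unitary matrix with at most $|G_f|^C$ non-zero entries in each row and in each column. The bases with $|G_f|<2$ can be listed explicitly.}

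\section{Notation and preliminary results}

\subsection{Notation}
The Haar measures on $A$ and $\hA$ are normalized by the Plancherel formula, and $\AhA$ carries their product. We write $|E|$ for the measure of a set $E$, $\#E$ for its cardinality and $\chi_E$ for its characteristic function. For an integer $\lambda$ we set $\lambda\cdot E=\{\lambda x:\ x\in E\}$. The symplectic bicharacter of $\AhA$ is
\[
\sigma((x,\xi),(y,\eta))=\langle y,\xi\rangle\overline{\langle x,\eta\rangle}.
\]
For a subgroup $L\subset\AhA$ let $L^\sigma=\{z:\ \sigma(z,w)=1\text{ for all }w\in L\}$. We call $L$ isotropic if $L\subset L^\sigma$. If $L$ is compact and open then so is $L^\sigma$, and $(L^\sigma)^\sigma=L$, $|L||L^\sigma|=1$. The symplectic Fourier transform
\[
\cF\Phi(z)=\int_{\AhA}\Phi(w)\overline{\sigma(z,w)}\,dw
\]
is an involution and turns convolutions into products.

\subsection{Preliminaries from time-frequency analysis}
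The following facts can be found in \cite{grochenig98,nicola}. The operator $\pi(z)\pi(w)$ is a unimodular multiple of $\pi(z+w)$, and
\begin{equation}\label{eq comm}
\pi(z)\pi(w)=\sigma(z,w)\pi(w)\pi(z).
\end{equation}
The function $V_gf$ is continuous, so that $S(f,g)$ is open, and
\begin{equation}\label{eq cov}
S(\pi(z)f,\pi(w)g)=S(f,g)+z-w,\qquad S(g,f)=-S(f,g).
\end{equation}
Moreover we have the orthogonality relations
\begin{equation}\label{eq moyal}
\int_{\AhA}V_{g_1}f_1\,\overline{V_{g_2}f_2}=\langle f_1,f_2\rangle\overline{\langle g_1,g_2\rangle}.
\end{equation}
If $\Phi\neq0$ and $\cF\Phi$ are both continuous and integrable, then
\begin{equation}\label{eq ds}
|\{\Phi\neq0\}|\,|\{\cF\Phi\neq0\}|\geq1.
\end{equation}
This is the Donoho--Stark inequality, which goes back to \cite{matolcsi}. It follows from $\|\cF\Phi\|_\infty\leq|\{\Phi\neq0\}|\,\|\Phi\|_\infty$ and the same estimate for $\cF\Phi$.

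The next identity is well known on $\mathbb{R}^d$; cf.\ \cite{jaming,gz}.

\begin{proposition}\label{pro product}
For $f_1,f_2,g_1,g_2\in L^2(A)$ we have
\[
\cF\big(V_{g_1}f_1\,\overline{V_{g_2}f_2}\big)=V_{f_2}f_1\,\overline{V_{g_2}g_1}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq comm}, $V_{\pi(z)g_2}(\pi(z)f_2)=\sigma(z,\cdot)V_{g_2}f_2$. Apply \eqref{eq moyal} with $\pi(z)f_2$ and $\pi(z)g_2$ in place of $f_2$ and $g_2$.
\end{proof}

\begin{proposition}\label{pro dim}
Let $g\neq0$, let $Y\subset\AhA$ be open, and let $E\subset L^2(A)$ be a subspace with $S(\phi,g)\subset Y$ for all $\phi\in E$. Then $\dim E\leq|Y|$.
\end{proposition}
\begin{proof}
Let $\|g\|=1$ and let $\phi_1,\ldots,\phi_n\in E$ be orthonormal. By \eqref{eq moyal} and Bessel's inequality, $n=\int_Y\sum_j|V_g\phi_j|^2\leq|Y|$.
\end{proof}

A {\it subcharacter of second degree} is a function $q$ which vanishes outside a compact open subgroup $H\subset A$, is continuous and unimodular on $H$, and is such that $q(x+y)\overline{q(x)q(y)}$ is a bicharacter of $H$. We will use the following results from \cite[Sections 3, 4 and 6]{nicola}.

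\begin{theorem}[Nicola]\label{thm nicola}\
\begin{itemize}
\item[(a)] Every compact open isotropic subgroup of $\AhA$ is contained in a maximal one. It is maximal if and only if it has measure $1$.
\item[(b)] A unit vector $h$ is maximally localized if and only if it is a multiple of a translate of a subcharacter of second degree. Then $G_h$ is a maximal compact open isotropic subgroup and $|V_hh|=\chi_{G_h}$. Every maximal compact open isotropic subgroup arises in this way.
\item[(c)] If $h$ is maximally localized, $\cG(h,\Lambda)$ is an orthonormal basis if and only if $\Lambda$ contains exactly one point of each coset of $G_h$.
\end{itemize}
\end{theorem}

Observe that $G_h^\sigma=G_h$, and that $\pi(z)h$ is a multiple of $h$ for $z\in G_h$. Hence $S(f,h)$ is a union of cosets of $G_h$, and
\[
n_h(f):=|S(f,h)|
\]
is the number of non-zero coefficients of $f$ in the basis $\cG(h,\Lambda)$.

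\begin{proposition}\label{pro terms}
Let $f,g\neq0$ and let $h$ be maximally localized. Then
\[
S(f,h)-S(g,h)=S(f,g)+G_h.
\]
In particular, $\max\{n_h(f),n_h(g)\}\leq|S(f,g)+G_h|\leq n_h(f)\,n_h(g)$.
\end{proposition}
\begin{proof}
By Proposition \ref{pro product}, the function $V_hf\,\overline{V_h(\pi(v)g)}$ has Fourier transform $V_{\pi(v)g}f\,\overline{V_hh}$. By \eqref{eq cov}, the former is non-zero if and only if $v\in S(f,h)-S(g,h)$, and the latter if and only if $v\in S(f,g)+G_h$.
\end{proof}

\subsection{Preliminaries on entropy}
Let $W$ be a finite Abelian group, and let $\ent$ denote the Shannon entropy. The Ruzsa distance between $W$-valued random variables, or between their laws, is
\[
d[X;Y]=\ent(X'-Y')-\tfrac12\ent(X)-\tfrac12\ent(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. We need the following standard facts \cite{tao}, \cite[Appendix A]{ggmt1}.
\begin{itemize}
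\item[(E1)] If $U$ is a function of $U_1$ and also a function of $U_2$, then $\ent(U)+\ent(U_1,U_2)\leq\ent(U_1)+\ent(U_2)$.
\item[(E2)] $d$ is non-negative and symmetric, and satisfies the triangle inequality. Moreover $d[X;X]=0$ if and only if $X$ is uniform on a coset of a subgroup.
\item[(E3)] If $X,Y,Z$ are independent, then
\[
0\leq\ent(X+Y+Z)-\ent(X+Y)\leq\ent(Y+Z)-\ent(Y).
\]
\item[(E4)] If $Z$ is independent of the pair $(U,V)$, then
\[
\ent(U+V)+\ent(Z)\leq\ent(U-Z)+\ent(V+Z).
\]
\end{itemize}
The upper bound in (E3) is the Kaimanovich--Vershik inequality, and (E4) is (E1) applied to $U_1=(U-Z,V+Z)$ and $U_2=(U,V)$. By averaging, (E1), (E3) and (E4) also hold conditionally on a further random variable.

\section{Some additive analysis on $\AhA$}\label{sec add}
In this section $f,g\in L^2(A)\setminus\{0\}$ and $S=S(f,g)$, and we assume that $K=|S|<\infty$. We first show that every element of $S+S$ has many representations as a sum.

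\begin{proposition}\label{pro popular}
For every $u\in S+S$ we have $|S\cap(u-S)|\geq1$. Consequently $|S+S|\leq K^2$, the set $S+S$ is compact and open, and its stabilizer $\{z:\ z+S+S=S+S\}$ is a compact open subgroup. In particular $S$ is relatively compact and $A$ contains a compact open subgroup.
\end{proposition}
\begin{proof}
Set $\Phi_u=V_gf\,\overline{V_f(\pi(u)g)}$. By Proposition \ref{pro product},
\begin{equation}\label{eq phi}
\cF\Phi_u=V_{\pi(u)g}f\,\overline{V_fg}.
\end{equation}
By \eqref{eq cov}, $\Phi_u$ has support $S\cap(u-S)$, which is non-empty, and $\cF\Phi_u$ has support $(S-u)\cap(-S)$, which is a translate of the same set. Hence \eqref{eq ds} gives $|S\cap(u-S)|^2\geq1$.

The function $\chi_S\ast\chi_S(u)=|S\cap(u-S)|$ is continuous, vanishes at infinity and has integral $K^2$. Thus the open set $S+S=\{\chi_S\ast\chi_S\geq1\}$ is compact and has measure at most $K^2$. The stabilizer of a non-empty compact open set is a compact open subgroup, and so is its projection to $A$.
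\end{proof}

The next result is where the exact vanishing of $V_gf$ outside $S$ is used arithmetically.

\begin{proposition}\label{pro dilates}
After replacing $f$ by a suitable time-frequency shift, the set $B=S\cap(-S)$ has the following properties. We have $|B|\geq1$. There is a compact open subgroup $L\supset L^\sigma$ such that $B$ is a union of cosets of $L^\sigma$ in $L$. If $B$ is regarded as a subset of the finite group $W=L/L^\sigma$, then
\[
\#(B-\lambda\cdot B)\leq K^3\,\#B
\]
for every integer $\lambda$ prime to $\#W$.
\end{proposition}
\begin{proof}
Let $H\subset A$ be a compact open subgroup, and let $G_0=H\times H^\bot$, so that $G_0^\sigma=G_0$ and $|G_0|=1$. The group $(\AhA)/G_0$ is discrete. Its quotient by its torsion subgroup is torsion-free, hence can be totally ordered, and $S$ has finite image in it. By \eqref{eq cov} we may assume that $0\in S$ and that the largest element of this image is $0$. Then the image of $B$ in $(\AhA)/G_0$ is a finite set of torsion elements. Therefore $B$ and $G_0$ generate a compact open subgroup $L$, and $L^\sigma\subset G_0\subset L$. Also $|B|\geq1$ by Proposition \ref{pro popular}.

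The function $\Phi=V_gf\,\overline{V_fg}$ has support $B$, and $\cF\Phi=\Phi$ by \eqref{eq phi}. As $\Phi$ vanishes outside $L$, its Fourier transform is $L^\sigma$-periodic. So $\Phi$ may be regarded as a function on $W$. The transform $\cF$ preserves the space of such functions, and
\begin{equation}\label{eq finite}
\Phi(z)=|L^\sigma|\sum_{w\in W}\Phi(w)\,\sigma(z,w)^{-1},\qquad z\in W.
\end{equation}
Here $|L^\sigma|=[G_0:L^\sigma]^{-1}$ is rational, and the numbers $\sigma(z,w)$ are roots of unity of order dividing $\#W$. Let $\gamma$ be a field automorphism of $\C$ which raises all these roots of unity to the power $\lambda$, and put $\Psi=\gamma\circ\Phi$. Applying $\gamma$ to \eqref{eq finite} gives $\Psi(z)=\cF\Psi(\lambda z)$. Hence $\Psi$ has support $B$ and $\cF\Psi$ has support $\lambda\cdot B$, as subsets of $W$.

For $v\in W$ the convolution $\Phi\ast(\sigma(v,\cdot)\Psi)$ vanishes outside $B+B\subset S+S$. Its Fourier transform is $\Phi(z)\,\cF\Psi(z-v)$, which has support $B\cap(v+\lambda\cdot B)$. We measure subsets of $W$ by their preimages in $L$. Then \eqref{eq ds} and Proposition \ref{pro popular} give
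\[
|B\cap(v+\lambda\cdot B)|\geq K^{-2},\qquad v\in B-\lambda\cdot B.
\]
Integrating in $v$ we obtain $K^{-2}|B-\lambda\cdot B|\leq|B|^2\leq K|B|$.
\end{proof}

Finally we show how to pass from an arbitrary subgroup to an isotropic one.

\begin{proposition}\label{pro iso}
For every compact open subgroup $Q\subset\AhA$ there is a maximal compact open isotropic subgroup $G$ such that
\[
|S+G|\leq\frac{|S+Q|^2}{|Q|}.
\]
\end{proposition}
\begin{proof}
The subgroup $Q\cap Q^\sigma$ is isotropic and has finite index in $Q$. Let $I$ be maximal among the isotropic subgroups between $Q\cap Q^\sigma$ and $Q$. Since $\sigma(z,z)=1$ for every $z$, maximality gives $Q\cap I^\sigma=I$.

Let $E$ be the span of the functions $\pi(z)f$, $z\in Q$. By \eqref{eq cov} and Proposition \ref{pro dim}, $\dim E\leq|S+Q|<\infty$. The operators $\pi(w)$, $w\in I$, commute and preserve $E$, so they have a common eigenvector $e\in E$. By \eqref{eq comm}, for $z\in Q$ the vector $\pi(z)e\in E$ is again a common eigenvector, with eigenvalues multiplied by $\sigma(w,z)$. Points $z$ in different cosets of $I$ give different systems of eigenvalues, hence orthogonal vectors. Thus $[Q:I]\leq|S+Q|$.

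By Theorem \ref{thm nicola}(a), $I$ is contained in a maximal compact open isotropic subgroup $G$, and $[G:I]=|I|^{-1}=[Q:I]/|Q|$. The conclusion follows from $|S+G|\leq[G:I]\,|S+I|\leq[G:I]\,|S+Q|$.
\end{proof}

\section{Sets with small sums of dilates}\label{sec pfr}
In this section $W$ is a finite Abelian group, $N\geq2$ is an integer with $N\cdot W=\{0\}$, and $R=\Z/N\Z$. We denote by $R^\times$ the group of units of $R$, and by $U_Q$ a uniform random variable on $Q$. Our aim is the following result.

\begin{theorem}\label{thm pfr}
For every $W$-valued random variable $X$ there is a subgroup $Q\subset W$ such that
\[
d[X;U_Q]\leq1000\ \E_{\lambda\in R^\times}\,d[X;\lambda X].
\]
\end{theorem}

It is convenient to work with conditioned random variables.

\begin{definition}
An {\rm ensemble} $\cX=(X\,|\,\omega)$ is a $W$-valued random variable $X$ together with an auxiliary random variable $\omega$ of finite range. We regard it as the random probability measure $\mu$ given by the conditional law of $X$. We set
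\[
\ent(\cX)=\ent(X\,|\,\omega),\qquad d[\cX;\cY]=\E\,d[\mu;\nu],\qquad k(\cX)=d[\cX;\cX],
\]
where $\mu,\nu$ are independent copies of the random measures of $\cX,\cY$. The ensemble is {\rm homogeneous} if, for every $\lambda\in R^\times$, the image $\lambda\mu$ of $\mu$ under multiplication by $\lambda$ has the same distribution as $\mu$.
\end{definition}

The triangle inequality extends to ensembles by averaging. For a fixed probability measure $\mu$, let $\mu^\circ$ be the homogeneous ensemble $\lambda\mu$, with $\lambda$ uniform in $R^\times$. For every homogeneous $\cX$ we have
\begin{equation}\label{eq orbit}
k(\mu^\circ)=\E_{\lambda\in R^\times}d[\mu;\lambda\mu],\qquad d[\cX;\mu^\circ]=d[\cX;\mu].
\end{equation}

Let $(X_i\,|\,\omega_i)$ be independent copies of a homogeneous ensemble $\cX$, and let $\omega$ denote the collection of all the $\omega_i$. By homogeneity, $\ent(\sum u_iX_i\,|\,\omega)$ does not depend on the choice of the units $u_i$. The ensembles
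\[
\cX^+=(X_1+X_2\,|\,\omega),\qquad\cX^-=(X_1\,|\,X_1+X_2,\omega)
\]
are homogeneous, and $\ent(\cX^\pm)=\ent(\cX)\pm k(\cX)$. They satisfy the fibring inequality of \cite{ggmt1},
\begin{equation}\label{eq fibring}
k(\cX^+)+k(\cX^-)\leq2k(\cX).
\end{equation}
Indeed, by the chain rule,
\begin{align*}
2\ent(\cX)+2k(\cX)&=\ent(X_1-X_3,X_2-X_4\,|\,\omega)\\
&\geq\ent(X_1+X_2-X_3-X_4\,|\,\omega)\\
&\qquad+\ent(X_1-X_3\,|\,X_1+X_2,X_3+X_4,\omega)\\
&=\ent(\cX^+)+k(\cX^+)+\ent(\cX^-)+k(\cX^-).
\end{align*}

\begin{proposition}\label{pro decrement}
Let $\eta=10^{-3}$. For every homogeneous ensemble $\cX$ there is a homogeneous ensemble $\cY$ with $k(\cY)+\eta\,d[\cX;\cY]\leq k(\cX)$.
\end{proposition}
\begin{proof}
Write $k=k(\cX)$ and $\theta=\ent(\cX)$. If $k=0$ we take $\cY=\cX$. Suppose, by contradiction, that $k>0$ and
\begin{equation}\label{eq contra}
k(\cY)+\eta\,d[\cX;\cY]>k\qquad\text{for all homogeneous }\cY.
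\end{equation}
Let $m=2^8$, and let $X_0,X_0',X_1,\ldots,X_m$ be independent copies of $\cX$, with $\omega$ as above.

\medskip
{\it Step 1: iterated sums grow slowly.} Define $\cS_0=\cX$ and $\cS_{j+1}=\cS_j^+$, so that $\cS_j$ is a sum of $2^j$ copies of $\cX$. Put $k_j=k(\cS_j)$ and $s_j=\ent(\cS_j)-\theta$; then $s_{j+1}=s_j+k_j$. By (E3), adding one more copy of $\cX$ to $\cS_j$ increases the entropy by at most $k$. Since conditioning does not increase entropy, and $\ent(\cS_j^-)=\theta+s_j-k_j$, we have
\[
d[\cX;\cS_j^-]\leq(\theta+s_j+k)-\tfrac12\theta-\tfrac12(\theta+s_j-k_j)=k+\tfrac12s_{j+1}.
\]
Together with \eqref{eq fibring} and \eqref{eq contra} this gives
\[
k_{j+1}-k\leq2(k_j-k)+\eta\big(k+\tfrac12s_{j+1}\big).
\]
We claim that $k_j-k\leq\eta k(3\cdot2^j-j-3)$ for $0\leq j\leq7$. This is clear for $j=0$. If it holds up to some $j\leq6$, then $k_i\leq2k$ for $i\leq j$. Hence $k+\frac12s_{j+1}\leq(j+2)k$, and the claim follows for $j+1$. Summing,
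\begin{equation}\label{eq growth}
s_8\leq8k+3\cdot255\,\eta k\leq9k.
\end{equation}

\medskip
{\it Step 2: arbitrary linear combinations.} For $c\in R^m$ write $c\cdot X=\sum_{i=1}^mc_iX_i$ and
\[
\delta(c)=\ent(X_0+c\cdot X\,|\,\omega)-\theta.
\]
If every $c_i$ is a unit or zero, then $\delta(c)\leq s_8+k\leq10k$, by homogeneity, (E3) and \eqref{eq growth}. Next apply (E4) with $U=X_0+c\cdot X$, $V=c'\cdot X$ and $Z=X_0'$. By (E3) we have $\ent(U-Z\,|\,\omega)\leq\ent(U\,|\,\omega)+k$, and so
\[
\delta(c+c')\leq\delta(c)+\delta(c')+k.
\]
Every element of $R$ has the form $u+v$ or $u+v+1$ with $u,v\in R^\times$. Indeed, modulo an odd prime power every residue is a sum of two units, and modulo a power of $2$ every even residue is. The Chinese remainder theorem then gives the assertion. Therefore
\begin{equation}\label{eq delta}
\delta(c)\leq32k\qquad\text{for all }c\in R^m.
\end{equation}

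\medskip
{\it Step 3: a random change of variables.} Let $P$ be uniform in $GL_m(R)$ and independent of everything else. Set $(Y_1,\ldots,Y_m)^t=P(X_1,\ldots,X_m)^t$ and
\[
a_r=\ent(Y_{r+1}\,|\,Y_1,\ldots,Y_r,P,\omega),\qquad b_r=a_0-a_r,\qquad0\leq r\leq m-1.
\]
The law of $P$ is invariant under invertible row operations. Exchanging two consecutive rows shows that $a_r$ is non-increasing. Since $P$ acts bijectively on $W^m$, the chain rule gives $\sum_ra_r=m\theta$. Also $a_0\leq\theta+32k$, by (E3) and \eqref{eq delta}. Hence
\begin{equation}\label{eq b}
\theta\leq a_0,\qquad b_r\geq b_0=0,\qquad\sum_{r=0}^{m-1}b_r=m(a_0-\theta)\leq32mk.
\end{equation}

Fix $r\leq m-2$, and write $U=Y_{r+1}$, $V=Y_{r+2}$ and $\Theta=(Y_1,\ldots,Y_r,P,\omega)$. Invariance under row operations gives, for every $\lambda\in R$,
\[
\ent(U\,|\,\Theta)=\ent(V+\lambda U\,|\,\Theta)=a_r,\qquad\ent(U\,|\,V,\Theta)=a_{r+1}.
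\]
Let $U'$ be a conditionally independent copy of $U$ given $(V,\Theta)$. The variable $U-\lambda U'$ is a function of $(U,U')$ and also of $(V+U,V+\lambda U')$, and these two pairs together determine $(U,U',V)$. By (E1),
\[
\ent(U-\lambda U'\,|\,\Theta)\leq4a_r-\ent(U,U',V\,|\,\Theta)=3a_r-2a_{r+1}.
\]
Let $\mu$ be the conditional law of $U$ given $(V,\Theta)$. For $\lambda\in R^\times$ it follows that
\[
\E\,d[\mu;\lambda\mu]=\ent(U-\lambda U'\,|\,V,\Theta)-a_{r+1}\leq3(b_{r+1}-b_r).
\]
Moreover, \eqref{eq delta} applied to minus the $(r+1)$-th row of $P$ gives
\[
\E\,d[\cX;\mu]\leq\theta+32k-\tfrac12\theta-\tfrac12a_{r+1}\leq32k+\tfrac12b_{r+1}.
\]
We now apply \eqref{eq contra} to $\cY=\mu^\circ$, for each value of $\mu$, and average using \eqref{eq orbit}. This yields
\[
k<3(b_{r+1}-b_r)+\eta\big(32k+\tfrac12b_{r+1}\big),\qquad0\leq r\leq m-2.
\]
Finally we average over $r$ with the weights $w_r=\frac{2(m-1-r)}{m(m-1)}$, which have sum $1$ and are at most $2/m$. By summation by parts and \eqref{eq b},
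\[
\sum_rw_r(b_{r+1}-b_r)=\frac{2}{m(m-1)}\sum_{r=0}^{m-1}b_r\leq\frac{64k}{255},\qquad\sum_rw_rb_{r+1}\leq64k.
\]
Thus $k<\big(\frac{192}{255}+64\eta\big)k<k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm pfr}]
Let $\nu$ be the law of $X$ and $\cX_0=\nu^\circ$. Proposition \ref{pro decrement} gives homogeneous ensembles $\cX_n$ such that, with $\kappa_n=k(\cX_n)$,
\[
\kappa_{n+1}+\eta\,d[\cX_n;\cX_{n+1}]\leq\kappa_n.
\]
The triangle inequality yields $d[\cX_0;\cX_n]\leq1000\kappa_0$. It also yields $\kappa_n\leq2d[\cX_n;\cX_{n+1}]$, so that $\kappa_n\leq(1-\eta/2)^n\kappa_0$, and it shows that the random measure $\mu$ of $\cX_n$ satisfies $\E\,d[\mu;\mu]\leq2\kappa_n$. Hence this random measure has a value $\mu_n$ with
\[
d[\cX_0;\mu_n]+n\,d[\mu_n;\mu_n]\leq1000\kappa_0+2n\kappa_n.
\]
A subsequence of $\mu_n$ converges to a probability measure $\mu_\infty$ on $W$. By continuity, $d[\mu_\infty;\mu_\infty]=0$ and $d[\cX_0;\mu_\infty]\leq1000\kappa_0$. By (E2), $\mu_\infty$ is uniform on a coset of a subgroup $Q$. The distance is translation invariant and $\lambda\cdot Q=Q$ for $\lambda\in R^\times$, so that $d[\cX_0;\mu_\infty]=d[X;U_Q]$. We conclude by \eqref{eq orbit}.
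\end{proof}

\begin{corollary}\label{cor coset}
Let $X$ be uniform on a non-empty set $B\subset W$, and suppose that $d[X;\lambda X]\leq\kappa$ for all $\lambda\in R^\times$. Then there are a subgroup $Q\subset W$ and $c\in W$ such that
\[
\#(B\cap(c+Q))\geq e^{-1000\kappa}\sqrt{\#B\,\#Q}.
\]
\end{corollary}
\begin{proof}
Take $Q$ from Theorem \ref{thm pfr}, and let $\bar X$ be the image of $X$ in $W/Q$. Then $d[X;U_Q]=\ent(\bar X)+\frac12\log(\#Q/\#B)$, and $\bar X$ takes some value with probability at least $e^{-\ent(\bar X)}$.
\end{proof}

The following consequence will not be used in the sequel.

\begin{corollary}\label{cor marton}
Let $B\subset W$ be non-empty, with $\#(B+B)\leq K\#B$. Then $B$ is covered by at most $(2K)^{O(\log N)}$ cosets of a subgroup of cardinality at most $\#B$. The implied constant is absolute.
\end{corollary}
\begin{proof}
We first recall the logarithmic bound for sums of dilates (cf.\ \cite{bukh,ggmt2}). Let $X,X',X''$ be independent and uniform on $B$, and put $\Delta(a)=\ent(X+aX')-\ent(X)$ for $a\in\Z$. Then $\Delta(1)\leq\log K$. Applying (E4) with $Z=-X''$, $Z=X''$ and $Z=aX''$, respectively, we get
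\begin{gather*}
\Delta(-1)\leq2\Delta(1),\qquad\Delta(a+b)\leq\Delta(a)+\Delta(b)+\Delta(-1),\\
\Delta(2a)\leq\Delta(-a)+\Delta(2).
\end{gather*}
The last estimate also uses $\ent(aX''+2aX')-\ent(aX'')\leq\Delta(2)$, which is the data processing inequality. By binary expansion, $\Delta(a)\leq\kappa:=2(1+5\log_2N)\log K$ for $1\leq|a|\leq N$.

Thus Corollary \ref{cor coset} applies, and it implies that $|\log(\#Q/\#B)|\leq2000\kappa$. The translates of $B\cap(c+Q)$ by points of $B$ in different cosets of $Q$ are disjoint subsets of $B+B$. Hence $B$ meets at most $Ke^{1000\kappa}\sqrt{\#B/\#Q}$ cosets of $Q$. If $\#Q>\#B$, we replace $Q$ by a subgroup of cardinality in $(\#B/N,\#B]$. In both cases at most $NKe^{2000\kappa}$ cosets are needed.
\end{proof}

\begin{remark}
The order $\log N$ cannot be improved. Let $N=p$ be prime, $\ell=\lfloor\sqrt p\rfloor$ and $B=\{0,\ldots,\ell-1\}^n\subset\Z_p^n$, so that one can take $K=2^n$. A subgroup of cardinality at most $\#B$ has dimension at most $n/2$. Each of its cosets contains at most $\ell^{n/2}$ points of $B$, so at least $\ell^{n/2}=K^{\frac12\log_2\ell}$ cosets are needed.
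\end{remark}

\section{Supports of finite measure}
We are now ready to prove the main result.

\begin{theorem}\label{thm main}
Let $A$ be an LCA group and let $f,g\in L^2(A)\setminus\{0\}$ satisfy $K=|S(f,g)|<\infty$. Then there is a maximally localized $h\in L^2(A)$ such that
\[
\max\{n_h(f),n_h(g)\}\leq|S(f,g)+G_h|\leq K^C,\qquad C=6004.
\]
Conversely, $|S(f,g)|\leq n_h(f)\,n_h(g)$ for every maximally localized $h$.
\end{theorem}
\begin{proof}
By Proposition \ref{pro terms} and Theorem \ref{thm nicola}(b), it suffices to find a maximal compact open isotropic subgroup $G$ with $|S+G|\leq K^C$, where $S=S(f,g)$. This problem is not affected by translating $S$, so we may take $B\subset S$ and $W=L/L^\sigma$ as in Proposition \ref{pro dilates}.

If $X$ is uniform on $B\subset W$, then $d[X;\lambda X]\leq3\log K$ for every $\lambda$ prime to $\#W$. We apply Corollary \ref{cor coset} with $N=\#W$ (its conclusion is obvious if $W$ is trivial) and pass to preimages in $L$. This gives a compact open subgroup $Q$ and a point $c$ such that $B'=B\cap(c+Q)$ satisfies
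\[
|B'|\geq K^{-3000}\sqrt{|B||Q|}\geq K^{-3000}|Q|^{1/2}.
\]
The translates of $B'$ by points of $S$ in different cosets of $Q$ are disjoint subsets of $S+S$. By Proposition \ref{pro popular}, $S$ meets at most $K^2/|B'|$ cosets of $Q$, and hence
\[
|S+Q|\leq K^{3002}|Q|^{1/2}.
\]
Proposition \ref{pro iso} now provides $G$ with $|S+G|\leq K^{6004}$.
\end{proof}

We also record the qualitative form of the result.

\begin{corollary}
Let $f,g\in L^2(A)\setminus\{0\}$. Then $|S(f,g)|<\infty$ if and only if $A$ contains a compact open subgroup $H$ such that $f$ and $g$ are finite linear combinations of time-frequency shifts of $\chi_H$.
\end{corollary}
\begin{proof}
If $|S(f,g)|<\infty$, then by Proposition \ref{pro popular} $A$ contains a compact open subgroup $H$ and $S(f,g)$ is relatively compact. Both implications now follow from Proposition \ref{pro terms} with $h=|H|^{-1/2}\chi_H$.
\end{proof}

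\begin{example}\label{ex sharp}
Let $A=\Z_2^n$ with the counting measure, and
\[
f_a(x)=2^{-n/2}\prod_{j=1}^na_j^{x_j},\qquad x\in\{0,1\}^n,
\]
where $|a_j|=1$ and $a_j^4\neq1$. For $n=1$ the phase space has four points, each of measure $1/2$, and $|V_{f_a}f_a|$ takes the values $1,0,|\mathrm{Re}\,a_1|,|\mathrm{Im}\,a_1|$. By taking products, $|G_{f_a}|=(3/2)^n$. Up to scalars there are finitely many maximally localized $h$ on $A$, and for each of them $\langle f_a,h\rangle$ is a non-zero polynomial in $a$. So, for almost every $a$ in the torus, we have
\[
n_h(f_a)=2^n=|G_{f_a}|^{\log2/\log(3/2)}\qquad\text{for all maximally localized }h.
\]
Thus Theorem \ref{thm main} fails for every $C<\log2/\log(3/2)$, even when $f=g$. Notice that the modulations of $f_a$ form a Gabor orthonormal basis.
\end{example}

\begin{remark}
No attempt was made to optimize the value $6004$. We do not know whether the exponent $\log2/\log(3/2)$ is always admissible in Theorem \ref{thm main}. The next section shows that it is when $K<2$.
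\end{remark}

\section{Supports of measure less than $2$}
We keep the notation $S=S(f,g)$ and $K=|S|$ of Section \ref{sec add}. We will use Kneser's theorem \cite{kneser} in the following form: if $E$ is a finite non-empty subset of an Abelian group and $E+E$ has trivial stabilizer, then $\#(E+E)\geq2\#E-1$.

\begin{proposition}\label{pro coset}
If $K<2$, then $S$ is contained in a coset of a compact open subgroup $L$ with $|L|\leq K^2$.
\end{proposition}
\begin{proof}
Let $L$ be the stabilizer of $S+S$. By Proposition \ref{pro popular} it is compact and open, and $|L|\leq|S+S|\leq K^2$. Let $\bar S$ be the image of $S$ in $(\AhA)/L$ and $n=\#\bar S$. We have to prove that $n=1$.

For a coset $i\in\bar S$ write $|S\cap i|=(1-\epsilon_i)|L|$, and put $\epsilon=\sum_i\epsilon_i$, so that $K=(n-\epsilon)|L|$. Since $|S+S|<2K$, Kneser's theorem gives $2n-1\leq\#(\bar S+\bar S)<2n-2\epsilon$. Hence $\#(\bar S+\bar S)=2n-1$ and $\epsilon<1/2$.

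For $t\in\bar S+\bar S$ let $I_t=\{i\in\bar S:\ t-i\in\bar S\}$. On the coset $t$ we have $\chi_S\ast\chi_S\geq1>K/2$. We average over this coset, and use $(1-x)(1-y)\leq1-\frac34(x+y)$ for $x,y\in[0,\frac12]$, to get
\begin{equation}\label{eq kneser}
\frac{n-\epsilon}2<\sum_{i\in I_t}(1-\epsilon_i)(1-\epsilon_{t-i})\leq\#I_t-\frac32\sum_{i\in I_t}\epsilon_i.
\end{equation}
In particular the integers $2\#I_t-n$ are non-negative. Each $i\in\bar S$ lies in exactly $n$ of the sets $I_t$, so these integers have sum $2n^2-n(2n-1)=n$.

If $n$ is odd, all $2n-1$ of them are positive, and therefore $n=1$. If $n$ is even, the number $e$ of positive ones is at most $n/2$. For the other $2n-1-e$ values of $t$, \eqref{eq kneser} reads $3\sum_{i\in I_t}\epsilon_i<\epsilon$. Summing over these $t$ gives $3(n-e)\epsilon<(2n-1-e)\epsilon$. This forces $\epsilon>0$ and $2e>n+1$, which is a contradiction.
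\end{proof}

\begin{definition}
A {\rm doublet} is a pair $(h,h')$ where $h$ is maximally localized and $h'=\tau h$. Here $\tau$ is a unimodular multiple of $\pi(z_0)$ for some $z_0\notin G_h$, and $\tau^2h=h$.
\end{definition}

For example, if $H\subset H'$ are compact open subgroups of $A$ with $[H':H]=2$, the normalized characteristic functions of $H$ and $H'\setminus H$ form a doublet.

For any doublet we have $2z_0\in G_h$. Thus $L=G_h\cup(z_0+G_h)$ is a subgroup of measure $2$, and $L^\sigma$ has index $2$ in $G_h$. We call $L$ the {\it group of the doublet}. It consists of four cosets of $L^\sigma$, each of measure $1/2$. Let $E$ be the span of the orthonormal vectors $h,h'$. If $w\notin L$, then $\pi(w)E$ is orthogonal to $E$. If $w\in L$, then by \eqref{eq comm} $\pi(w)$ acts on $E$, up to a unimodular factor, as
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}0&-1\\1&0\end{pmatrix},
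\]
according to the coset of $w$. The first two cosets are $L^\sigma$ and $G_h\setminus L^\sigma$. Hence, for $f=a_0h+a_1h'$ and $g=b_0h+b_1h'$, the function $|V_gf|$ vanishes outside $L$, and its values on the four cosets are
\begin{equation}\label{eq four}
|a_0\bar b_0+a_1\bar b_1|,\quad|a_0\bar b_0-a_1\bar b_1|,\quad|a_0\bar b_1+a_1\bar b_0|,\quad|a_0\bar b_1-a_1\bar b_0|.
\end{equation}

\begin{theorem}\label{thm small}
Let $f,g\in L^2(A)\setminus\{0\}$.
\begin{itemize}
\item[(a)] If $|S(f,g)|<2$, then $|S(f,g)|\in\{1,3/2\}$.
\item[(b)] $|S(f,g)|=3/2$ if and only if
\[
f=c_1\pi(z)(h+ah'),\qquad g=c_2(\bar ah-h')
\]
for some doublet $(h,h')$, $z\in\AhA$ and $c_1,c_2,a\in\C\setminus\{0\}$ with $a^4\neq1$.
\item[(c)] $|G_f|=3/2$ if and only if $f=c(h+ah')$ for some doublet $(h,h')$, $c\neq0$ and $a\in\C$ with $|a|=1$, $a^4\neq1$. In that case $G_f=L\setminus(G_h\setminus L^\sigma)$, where $L$ is the group of the doublet.
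\end{itemize}
\end{theorem}
\begin{proof}
We normalize $\|f\|=\|g\|=1$.

(a) Let $L$ be as in Proposition \ref{pro coset}. After a time-frequency shift of $f$ we have $S\subset L$. For $z\in L^\sigma$, Proposition \ref{pro product} and \eqref{eq moyal} give
\[
V_ff(z)\overline{V_gg(z)}=\cF(|V_gf|^2)(z)=1.
\]
By the case of equality in the Cauchy--Schwarz inequality, $f$ and $g$ are eigenvectors of $\pi(z)$ with the same eigenvalue. It follows that $S$ is a union of cosets of $L^\sigma$ and, by \eqref{eq comm}, that $L^\sigma$ is isotropic. Let $G\supset L^\sigma$ be a maximal compact open isotropic subgroup. Then $G=G^\sigma\subset L$, so $\ell=|L|=[L:G]$ is an integer, and $K$ is an integer multiple of $|L^\sigma|=1/\ell$. Moreover $K\leq\ell\leq K^2<4$. If $\ell=1$, then $K=1$. If $\ell=2$, then $\sqrt2\leq K<2$ forces $K=3/2$. The case $\ell=3$ is impossible, since no multiple of $1/3$ lies in $[\sqrt3,2)$.

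(b) and (c). The conditions are sufficient by \eqref{eq four}, which also gives the formula for $G_f$. Conversely, let $K=3/2$. Then $\ell=2$, and $S$ consists of three of the four cosets of $L^\sigma$ in $L$. The group $L/L^\sigma$ carries a non-degenerate alternating bicharacter, so it is isomorphic to $\Z_2^2$. Each of the three subgroups $G$ strictly between $L^\sigma$ and $L$ is isotropic and has measure $1$.

Fix such a $G$ and a maximally localized $h$ with $G_h=G$. The basis $\cG(h,\Lambda)$ consists of common eigenvectors of the operators $\pi(z)$, $z\in L^\sigma$. By \eqref{eq comm}, two of them have the same eigenvalues if and only if their indices differ by an element of $L$. After replacing $h$ by a time-frequency shift, $f$ and $g$ therefore lie in the span of $h$ and $\pi(z_0)h$, where $z_0\in L\setminus G$. Since $2z_0\in G$, a suitable unimodular multiple $\tau$ of $\pi(z_0)$ satisfies $\tau^2h=h$. Thus \eqref{eq four} applies, with $h'=\tau h$.

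For (b), we shift $f$ at the outset so that the missing coset is $L^\sigma$. Then $\langle f,g\rangle=0$, so $(b_0,b_1)$ is proportional to $(\bar a_1,-\bar a_0)$. The last three values in \eqref{eq four} are non-zero exactly when $a_0a_1\neq0$ and $a_0^4\neq a_1^4$.

For (c), we have $0\in S$ and no shift of $f$ is needed. We choose as $G$ the union of $L^\sigma$ and the missing coset. Then $|a_0|=|a_1|$, and the last two values in \eqref{eq four} are non-zero exactly when $a=a_1/a_0$ is neither real nor purely imaginary.
\end{proof}

\begin{remark}
A finite group of odd order has no doublets, so in that case $|S(f,g)|$ takes no value in $(1,2)$. The value $2$ occurs on every non-trivial LCA group with a compact open subgroup: take $g=h$ maximally localized and $f=h+\pi(z)h$ with $z\notin G_h$.
\end{remark}

\section{Gabor orthonormal bases with finite time-frequency support}
We conclude with the consequences for Gabor orthonormal bases. Both statements below extend the classification of the bases with $|G_f|=1$ in \cite{nicola}.

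\begin{theorem}\label{thm band}
Let $\cG(f,\Gamma)$ be an orthonormal basis of $L^2(A)$ with $|G_f|<\infty$, and let $C$ be as in Theorem \ref{thm main}. There is a maximally localized Gabor orthonormal basis $\cG(h,\Lambda)$ such that the unitary matrix
\[
\big(\langle\pi(\gamma)f,\pi(\lambda)h\rangle\big)_{\gamma\in\Gamma,\,\lambda\in\Lambda}
\]
has at most $|G_f|^C$ non-zero entries in each row and in each column.
\end{theorem}
\begin{proof}
Take $h$ from Theorem \ref{thm main} with $g=f$, and let $D=S(f,h)$. The entry with indices $(\gamma,\lambda)$ is non-zero if and only if $\lambda-\gamma\in D$. So every row has $n_h(f)\leq|G_f|^C$ non-zero entries.

Now fix $\lambda$. For $\gamma\in\Gamma\cap(\lambda-D)$, by \eqref{eq cov} and Proposition \ref{pro terms},
\[
S(\pi(\gamma)f,h)=\gamma+D\subset\lambda+D-D=\lambda+G_f+G_h.
\]
These vectors $\pi(\gamma)f$ are orthonormal. By Proposition \ref{pro dim} there are at most $|G_f+G_h|\leq|G_f|^C$ of them.
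\end{proof}

\begin{theorem}\label{thm basis}
Let $f\in L^2(A)$ and $\Gamma\subset\AhA$. Then $\cG(f,\Gamma)$ is an orthonormal basis with $|G_f|<2$ if and only if one of the following holds.
\begin{itemize}
\item[(a)] $f$ is maximally localized and $\Gamma$ contains exactly one point of each coset of $G_f$.
\item[(b)] $f=2^{-1/2}c(h+ah')$, where $(h,h')$ is a doublet with group $L$, $|c|=|a|=1$ and $a^4\neq1$. Moreover $\Gamma$ contains exactly two points of each coset of $L$, and their difference lies in $G_h\setminus L^\sigma$.
\end{itemize}
\end{theorem}
\begin{proof}
By Theorems \ref{thm small} and \ref{thm nicola}(c), we only have to determine $\Gamma$ when $f$ is as in (b). Let $E$ be the span of $h$ and $h'$. The plane $\pi(z)E$ depends only on the coset $z+L$ and contains $\pi(z)f$. By Theorem \ref{thm nicola}(c), $L^2(A)$ is the orthogonal sum of these planes. Hence $\cG(f,\Gamma)$ is an orthonormal basis if and only if each coset of $L$ contains exactly two points $\gamma,\gamma'$ of $\Gamma$, and $\pi(\gamma)f$ is orthogonal to $\pi(\gamma')f$. The last condition means that $\gamma-\gamma'\in L\setminus G_f=G_h\setminus L^\sigma$.
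\end{proof}

\end{document}
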